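\documentclass[a4paper,10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Th}{\mathcal T_h}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Cgr}{C_{\rm gr}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\title{A weak maximum principle and H\"older estimates for general-order finite element methods on arbitrary polytopes}
\author{Claude}
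\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that finite element solutions of homogeneous scalar elliptic equations are bounded by a mesh-independent multiple of their boundary values. Schatz showed this for the Laplacian on polygons, and Leykekhman and Li on convex polyhedra, in both cases on quasi-uniform meshes. Our result holds on nonconvex polytopes in every dimension; for measurable coefficients and nonlinear operators of $p$-growth; on algebraically graded meshes; for Lagrange elements of any order and for nodal Crouzeix--Raviart elements. In the same setting, and with no angle condition, we obtain uniform H\"older estimates of De Giorgi--Nash type and a Harnack inequality whose remainder is smaller than any power of the mesh size. A counterexample in dimension $d\ge3$ shows that shape-regularity alone is not enough.
\end{abstract}

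\section{Introduction}

\paragraph*{State-of-the-art.}
Solutions of scalar elliptic equations in divergence form obey a maximum principle, and they are H\"older continuous even if the coefficients are merely measurable. Both facts are proved by testing the equation with truncations of the solution, which are not finite element functions. For piecewise linear elements, angle conditions on the mesh repair the argument~\cite{CiaRav}. Without them, or for higher orders, the discrete maximum principle fails in general~\cite{DDS,HM}; see~\cite{BJK} for a survey.

A substitute is the \emph{weak discrete maximum principle}
\begin{equation}\label{wmp}
\norm{u_h}_{L^\infty(\Omega)}\le C\norm{u_h}_{L^\infty(\partial\Omega)}
\end{equation}
for discrete solutions $u_h$ of the homogeneous equation, with $C$ independent of the mesh size. For the Laplacian and quasi-uniform meshes, \eqref{wmp} was proved in~\cite{Schatz} on plane polygons, in~\cite{LL} on convex polyhedra, and in~\cite{LQXY} on curvilinear polyhedra with edge openings smaller than~$\pi$. These proofs estimate Green's functions by elliptic regularity. To the best of our knowledge, \eqref{wmp} has remained open on nonconvex polyhedra, even for the Laplacian, and for equations with measurable coefficients.

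The situation for H\"older estimates is similar. Discrete versions of the De Giorgi--Nash theory are developed in~\cite{AC} and, on general shape-regular meshes, in~\cite{DSS}. They concern piecewise linear elements and need a sign condition on the stiffness matrix, which ties the angles of the mesh to the coefficients. Meyers-type estimates \cite[Ch.~8]{BS} avoid this condition, but for linear equations they give H\"older bounds only if $d=2$. A Harnack inequality for piecewise linear discrete harmonic functions, under restrictions on the mesh near the boundary, is given in~\cite{LP}.

\paragraph*{Goals of the paper.}
We establish these pointwise estimates with no angle condition and no regularity of the coefficients.
\begin{itemize}
\item We prove~\eqref{wmp} on every polytope in $\R^d$, for linear and nonlinear operators, elements of any order, and quasi-uniform or algebraically graded meshes (Theorem~\ref{thm:wmp}).
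\item We deduce maximum-norm stability, up to a logarithm, of the Ritz projection on nonconvex polyhedra (Corollary~\ref{cor:ritz}).
\item We prove uniform H\"older estimates up to the boundary (Theorem~\ref{thm:holder}) and a Harnack inequality with a small remainder (Theorem~\ref{thm:harnack}).
\item We show that, for $d\ge3$, the maximum principle and the H\"older estimates fail on some shape-regular meshes with geometric grading (Theorem~\ref{thm:counter}). Thus the angle condition in~\cite{DSS} cannot be dropped unless the grading is restricted.
\end{itemize}

The approach uses some tools from the analysis of a Darcy--Forchheimer scheme by Botti, Mascotto, and Mosconi~\cite{BMM}, who build on~\cite{GW}. They regard the discrete solution as a pair, made of a potential and of a flux that lies only in a Lebesgue space. They lift the data into the flux by broken Sobolev inequalities, and they pass to the limit using a priori bounds and the vanishing moments of the jumps, with no extra regularity of the solution. Such an argument gives no rate, but it is invariant under dilations. We apply an argument of this kind to magnifications of discrete solutions, along which the domain, the mesh, and the operator all vary. Every limit solves \emph{some} scalar elliptic equation, and the pointwise properties of the limits can be transferred back to the discrete solution at all scales above the mesh size.

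Two further ideas are borrowed. The transfer of regularity by compactness and iteration is the method of Avellaneda and Lin~\cite{AL}. The identification of limits under varying coefficients is the div--curl argument of H-convergence~\cite{MT}, which was applied to numerical schemes in~\cite{EG}; it replaces the monotonicity argument of~\cite{BMM}.

\paragraph*{Outline of the remainder of the paper.}
Section~\ref{sec:model} presents the model problem and the continuous estimates that we need. Meshes, spaces, and inequalities are collected in Section~\ref{sec:spaces}, and the method is given in Section~\ref{sec:method}. Section~\ref{sec:conv} treats the convergence of rescaled solutions. H\"older estimates are derived in Section~\ref{sec:holder}, and the Harnack inequality and the maximum principle in Section~\ref{sec:wmp}. Section~\ref{sec:counter} contains the counterexample and Section~\ref{sec:concl} some conclusions. Appendix~\ref{app} reduces the continuous estimates to classical results.

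\subsection{Functional setting}
We fix $d\ge2$ and $p\in(1,\infty)$; a prime denotes the conjugate exponent. The open ball with center $x$ and radius $r$ is $B(x,r)$, and $B_r:=B(0,r)$. The mean of $v$ over a ball $B$ is $\mean{v}_B$. The symbols $\sup$, $\inf$, and $\osc=\sup-\inf$ are understood in the essential sense. The total variation of $v$ on an open set $O$ is $|Dv|(O)$.

The domain $\Omega\subset\R^d$ is a \emph{polytope}, i.e., the interior of a finite union of closed $d$-simplices. It need not be convex or Lipschitz. Since $\Omega$ is bounded and its complement is a finite union of convex polyhedra with nonempty interior, there is $c_\Omega>0$ such that
\begin{equation}\label{density}
|B(y,r)\setminus\Omega|\ge c_\Omega|B(y,r)|\qquad\forall y\in\R^d\setminus\Omega,\ \forall r>0.
\end{equation}
Functions on $\Omega$ are always extended by zero to~$\R^d$.

\section{The model problem}\label{sec:model}
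Let $\Acal:\Omega\times\R^d\to\R^d$ be measurable in the first variable and continuous in the second, and assume that, for positive $c_0$ and $c_1$,
\begin{equation}\label{structure}
\Acal(x,\xi)\cdot\xi\ge c_0|\xi|^p,\qquad |\Acal(x,\xi)|\le c_1|\xi|^{p-1}.
\end{equation}
Examples are the $p$-Laplacian and, for $p=2$, $\Acal(x,\xi)=A(x)\xi$ with a bounded, uniformly elliptic, possibly nonsymmetric matrix~$A$. We consider the Dirichlet problem for
\begin{equation}\label{model}
-\dive\Acal(x,\nabla u)=f-\dive F\qquad\text{in }\Omega .
\end{equation}
Given a finite $q>d$ with $q\ge p$, we assume that
\begin{equation}\label{data}
F\in L^s(\Omega)^d,\quad s:=\frac q{p-1};\qquad f\in L^t(\Omega),\quad 1<t<\infty,\quad \frac1t<\frac1s+\frac1d .
\end{equation}
For $p=2$, a suitable choice of $q$ covers the classical range $s>d$, $t>d/2$.

Limits of discrete solutions will solve equations that we cannot identify, so we describe them by an inequality. Fix $\lambda>0$ and a closed, possibly empty, set $Z\subset\R^d$. We write $u\in\Scal(Z)$ if $u\in W^{1,p}_{\rm loc}(B_1)\cap L^p(B_1)$ and there is $\sigma\in L^{p'}_{\rm loc}(B_1)^d$ such that
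\begin{subequations}
\begin{gather}
\dive\sigma=0\quad\text{and}\quad\lambda\big(|\nabla u|^p+|\sigma|^{p'}\big)\le\sigma\cdot\nabla u\qquad\text{in }B_1\setminus Z,\label{S1}\\
|\{u=0\}\cap B(y,r)|\ge c_\Omega|B(y,r)|\qquad\text{if } y\in Z\text{ and } B(y,r)\subset B_1.\label{S2}
\end{gather}
\end{subequations}
The next result is a form of the classical theory; see Appendix~\ref{app}.

\begin{proposition}\label{prop:cont}
There exist $\alpha_0\in(0,1)$, $C_0$, and $C_H\ge1$, depending only on $d$, $p$, $\lambda$, and $c_\Omega$, such that every $u\in\Scal(Z)$ satisfies
\begin{equation}\label{cont-holder}
\osc_{B_r}u\le C_0r^{\alpha_0}\norm{u}_{L^p(B_1)}\qquad\forall r\in(0,1/16].
\end{equation}
If $Z\cap B_1=\emptyset$, then $u$ is continuous in $B_1$. If in addition $u\ge0$, then
\begin{equation}\label{cont-harnack}
\sup_{B_{3/4}}u\le C_H\inf_{B_{3/4}}u .
\end{equation}
\end{proposition}

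\section{Finite element spaces and functional inequalities}\label{sec:spaces}

\subsection{Meshes and finite element spaces}

\paragraph*{Meshes.}
Let $\Th$ be a conforming mesh of $\overline\Omega$ made of closed simplices. Each element $K$ has diameter $h_K$ and contains a ball of radius $h_K/\gamma$, where $\gamma$ is the shape-regularity parameter. We assume that there are $a\in(0,1]$ and $\Cgr\ge1$ such that
\begin{equation}\label{grading}
h_{K'}\le\Cgr\,h_K^{a}\big(h_K+\dist(K,K')\big)^{1-a}\qquad\forall K,K'\in\Th .
\end{equation}
For $a=1$, this is quasi-uniformity. Condition~\eqref{grading} also holds for the usual meshes graded towards a set $\Sigma$ of corners or edges, where $h_K$ is comparable to $h(\dist(K,\Sigma)+h^{1/a})^{1-a}$ for a parameter~$h$.

Given an open set $O$, we denote by $O^+$ the union of the elements that meet $O$, and by $h(O)$ their largest diameter. For $x\in K$, \eqref{grading} gives
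\begin{equation}\label{upper}
h(B(x,r))\le2\Cgr\,r\,(h_K/r)^a\qquad\forall r\ge h_K .
\end{equation}
Exchanging $K$ and $K'$ in~\eqref{grading}, we find for every $L\ge1$ a constant $c_L>0$ such that
\begin{equation}\label{lower}
h_{K'}\ge c_Lh_K\qquad\text{for all $K'$ that meet }B(x,Lh_K).
\end{equation}

\paragraph*{Finite element spaces.}
We fix an order $k$ and one of the following sets of nodes on each element.
\begin{itemize}
\item[(L)] \emph{Lagrange elements}, $d\ge2$, $k\ge1$: the equispaced nodes of order~$k$.
\item[(CR1)] \emph{Crouzeix--Raviart elements}~\cite{CR}, $d\ge2$, $k=1$: the barycenters of the facets.
\item[(CR$k$)] \emph{Crouzeix--Raviart elements}, $d=2$, $k$ odd: the $k$ Gauss points of each edge and the interior equispaced nodes of order~$k$.
\end{itemize}
These nodes are unisolvent for polynomials of degree at most~$k$. In case (CR$k$), a polynomial vanishing at the Gauss points is a multiple of the odd Legendre polynomial on each edge. Going around the triangle shows that it vanishes on the boundary, and the interior nodes determine the remaining bubble.

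The space $V_h$ consists of the piecewise polynomials of degree at most $k$ that are single-valued at the nodes. Its subspace $V_h^0$ consists of the functions vanishing at the nodes on~$\partial\Omega$. The nodal interpolant is $I_h$ and the broken gradient is~$\nabla_h$. A point value $v(x)$ means $v_{|K}(x)$ for some element $K\ni x$.

We call an open set $O$ \emph{admissible} for $v\in V_h$ if $O\subset\Omega$ or $v\in V_h^0$. In that case, the jump $[v]$ of the extended function has zero mean on every facet that meets~$O$.

\paragraph*{Constants.}
Generic constants $C$ may depend on $d$, $p$, $k$, $\gamma$, $a$, $\Cgr$, $c_\Omega$, $\lambda$, and the exponents in the statement at hand. These quantities do not change under translations and dilations. Any further dependence is indicated. We use inverse estimates and the equivalence of norms of polynomials on an element without comment.

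\subsection{Inequalities in the finite element spaces}
Inequality~\eqref{sobolev} below is the broken Sobolev--Poincar\'e inequality used in~\cite{BMM}; see also~\cite{BM}. We need constants that do not depend on the domain, so we argue through functions of bounded variation, as in~\cite{DE}.

\begin{lemma}[Broken inequalities]\label{lem:broken}
Let the bounded open set $O$ be admissible for $v\in V_h$, and let $r,m\in(1,\infty)$ and $\varphi\in C_c^\infty(O)$. Then
\begin{subequations}
\begin{align}
\big|D(|v|^{m-1}v)\big|(O)&\le C\Big(\int_{O^+}|v|^{(m-1)r'}\Big)^{1/r'}\norm{\nabla_hv}_{L^r(O^+)},\label{bv}\\
\Big|\int_O(v\nabla\varphi+\varphi\nabla_hv)\Big|&\le C\,h(O)\norm{\nabla\varphi}_{L^\infty}\norm{\nabla_hv}_{L^1(O^+)}.\label{consistency}
\end{align}
If $r<d$ and $v\in V_h^0$, then
\begin{equation}\label{sobolev}
\norm{v}_{L^{rd/(d-r)}(\Omega)}\le C\norm{\nabla_hv}_{L^r(\Omega)} .
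\end{equation}
\end{subequations}
\end{lemma}
\begin{proof}
Let $e$ be a facet meeting $O$, with diameter $h_e$, and let $\omega_e\subset O^+$ be the union of the adjacent elements. The jump has zero mean on $e$, so it vanishes at some point of~$e$. Hence
\begin{equation}\label{jump}
\norm{[v]}_{L^1(e)}\le C|e|\,h_e\norm{\nabla_hv}_{L^\infty(\omega_e)}\le C\norm{\nabla_hv}_{L^1(\omega_e)} .
\end{equation}
The jump of $|v|^{m-1}v$ is at most $m\norm{v}^{m-1}_{L^\infty(\omega_e)}|[v]|$. Adding the contributions of the elements and of the facets, and using H\"older's inequality, we get~\eqref{bv}.

After an integration by parts on each element, the integral in~\eqref{consistency} is a sum of terms $\int_e[v]\varphi\,n_e$ with unit normals~$n_e$. In each of them we may subtract from $\varphi$ its value at a point of~$e$. Then~\eqref{jump} gives~\eqref{consistency}.

Finally, take for $O$ a ball containing $\overline\Omega$, and let $m=r(d-1)/(d-r)$. Both $(m-1)r'$ and $md/(d-1)$ equal $rd/(d-r)$. So~\eqref{sobolev} follows from~\eqref{bv} and the embedding of $BV(\R^d)$ in $L^{d/(d-1)}(\R^d)$.
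\end{proof}

The next lemma is a superapproximation property in the sense of~\cite{NS}.

\begin{lemma}[Discrete product rule]
Let $v\in V_h$, $K\in\Th$, and $x_K\in K$. For $\varphi$ of class $C^1$ and $C^2$, respectively, we have
\begin{subequations}
\begin{align}
\norm{\nabla I_h(\varphi v)-\varphi(x_K)\nabla v}_{L^\infty(K)}&\le C\norm{\nabla\varphi}_{L^\infty(K)}\norm{v}_{L^\infty(K)},\label{prod1}\\
\norm{\nabla I_h(\varphi v)-\varphi(x_K)\nabla v-v\nabla\varphi}_{L^\infty(K)}&\le Ch_K\norm{\varphi}_{C^2(K)}\norm{v}_{W^{1,\infty}(K)} .\label{prod2}
\end{align}
\end{subequations}
\end{lemma}
\begin{proof}
Set $\psi:=\varphi-\varphi(x_K)$. On $K$ we have $I_h(\varphi v)-\varphi(x_K)v=I_h(\psi v)$. The stability of $I_h$ in $L^\infty(K)$ and an inverse estimate give~\eqref{prod1}. Next, write
\[
\nabla I_h(\psi v)=v(x_K)\nabla I_h\varphi+\nabla I_h\big(\psi\,(v-v(x_K))\big).
\]
The last term is bounded by $Ch_K\norm{\nabla\varphi}_{L^\infty(K)}\norm{\nabla v}_{L^\infty(K)}$. Together with $\norm{\nabla(I_h\varphi-\varphi)}_{L^\infty(K)}\le Ch_K\norm{\varphi}_{C^2(K)}$, this gives~\eqref{prod2}.
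\end{proof}

\section{A general-order method}\label{sec:method}
Given $g_h\in V_h$, the standard discretization of~\eqref{model} reads: find $u_h\in g_h+V_h^0$ such that
\begin{equation}\label{method}
\int_\Omega\Acal(x,\nabla_hu_h)\cdot\nabla_hv=\int_\Omega fv+\int_\Omega F\cdot\nabla_hv\qquad\forall v\in V_h^0 .
\end{equation}
A solution exists by coercivity and Brouwer's theorem. Our estimates hold for every solution.

We retain only the following structure. Given a nonnegative $G\in L^p(\Omega)$, we call $(u,\sigma)\in V_h\times L^{p'}(\Omega)^d$ a \emph{discrete pair} with constant $\lambda$ and defect $G$ if
\begin{subequations}
\begin{align}
\int_\Omega\sigma\cdot\nabla_hv&=0&&\forall v\in V_h^0,\label{P1}\\
\lambda\int_K\big(|\nabla u|^p+|\sigma|^{p'}\big)&\le\int_K\sigma\cdot\nabla u+\int_KG^p&&\forall K\in\Th .\label{P2}
\end{align}
\end{subequations}
We may add a constant to $u$ in $\Omega$, or change the signs of both $u$ and~$\sigma$. Moreover, for $x_0\in\R^d$ and $R,M>0$, the functions
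\begin{equation}\label{scaling}
M^{-1}u(x_0+R\,\cdot),\qquad (R/M)^{p-1}\sigma(x_0+R\,\cdot),\qquad (R/M)\,G(x_0+R\,\cdot)
\end{equation}
form a discrete pair and its defect on the rescaled mesh, with the same~$\lambda$.

\begin{lemma}\label{lem:pair}
\emph{(i)} If $u_h$ solves~\eqref{method}, then there is $\sigma$ such that $(u_h,\sigma)$ is a discrete pair. Its constant $\lambda$ depends only on $p$, $c_0$, $c_1$, and its defect satisfies
\[
\norm{G}_{L^q(\Omega)}\le C\big(\norm{F}_{L^s(\Omega)}+\norm{f}_{L^t(\Omega)}\big)^{1/(p-1)},
\]
where $C$ also depends on $c_0$, $c_1$, and $|\Omega|$. In particular, $G=0$ if $f=0$ and $F=0$.

\emph{(ii)} If $(u,\sigma)$ is a discrete pair and $g\in V_h$, then $(u-g,\sigma)$ is a discrete pair with constant $2^{-p}\lambda$ and defect $G+C|\nabla_hg|$.
\end{lemma}
\begin{proof}
(i) By~\eqref{data}, \eqref{sobolev}, and H\"older's inequality, $\norm{v}_{L^{t'}}\le C\norm{\nabla_hv}_{L^{s'}}$ on~$V_h^0$. The Hahn--Banach theorem yields a field $F_f$ with $\norm{F_f}_{L^s}\le C\norm{f}_{L^t}$ and $\int_\Omega fv=\int_\Omega F_f\cdot\nabla_hv$ for all $v\in V_h^0$. Then $\sigma:=\Acal(x,\nabla_hu_h)-F-F_f$ satisfies~\eqref{P1}. By~\eqref{structure} and Young's inequality,
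\[
\sigma\cdot\nabla_hu_h\ge\tfrac{c_0}2|\nabla_hu_h|^p-C|F+F_f|^{p'},\qquad
|\sigma|^{p'}\le2^{p'}\big(c_1^{p'}|\nabla_hu_h|^p+|F+F_f|^{p'}\big).
\]
This gives~\eqref{P2} with $G=C|F+F_f|^{1/(p-1)}$.

(ii) Use $|\nabla(u-g)|^p\le2^{p-1}(|\nabla u|^p+|\nabla g|^p)$ and $|\sigma\cdot\nabla g|\le\frac\lambda2|\sigma|^{p'}+C|\nabla g|^p$ in~\eqref{P2}.
\end{proof}

\begin{lemma}[Caccioppoli inequality]\label{lem:cacc}
Let $(u,\sigma)$ be a discrete pair and let $O$ be admissible for~$u$. For $\zeta\in C_c^\infty(O)$ with $0\le\zeta\le1$, we have
\[
\int_\Omega\zeta^p\big(|\nabla_hu|^p+|\sigma|^{p'}\big)\le C\int_{O^+}\big(\norm{\nabla\zeta}_{L^\infty}^p|u|^p+G^p\big).
\]
\end{lemma}
\begin{proof}
By admissibility, $I_h(\zeta^pu)\in V_h^0$. We take it as a test function in~\eqref{P1}. Let $\zeta_K:=\max_K\zeta$. We apply~\eqref{prod1} with $\varphi=\zeta^p$ and a point $x_K$ where the maximum is attained. With~\eqref{P2}, we obtain
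\[
\lambda\sum_K\zeta_K^p\int_K\big(|\nabla u|^p+|\sigma|^{p'}\big)\le\int_{O^+}G^p+C\norm{\nabla\zeta}_{L^\infty}\sum_K\zeta_K^{p-1}\norm{\sigma}_{L^{p'}(K)}\norm{u}_{L^p(K)} .
\]
Since $(p-1)p'=p$, Young's inequality absorbs the flux into the left-hand side.
\end{proof}

\begin{remark}
Condition~\eqref{P2} is imposed only after integration over elements, so it also covers the dual mixed scheme of~\cite{BMM}, for odd orders and Dirichlet conditions. Let $\kappa>2$ be the Forchheimer exponent, and assume that the inverse permeability and the source are bounded. In that scheme, $-\nabla_hu_h$ is the elementwise $L^2$ projection of the Darcy--Forchheimer law evaluated at a piecewise polynomial velocity~$w_h$. Hence
\[
-\int_Kw_h\cdot\nabla u_h\ge c\int_K|w_h|^\kappa,\qquad\int_K|\nabla u_h|^{\kappa'}\le C\int_K(|w_h|^\kappa+1),
\]
with constants depending on the physical parameters. Lifting the source as in Lemma~\ref{lem:pair}, we obtain a discrete pair with $p=\kappa'$. Theorem~\ref{thm:holder} therefore applies to the discrete potential.
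\end{remark}

\section{Convergence analysis for rescaled solutions}\label{sec:conv}
The rest of the analysis has the following steps:
\begin{itemize}
\item identify the limits of rescaled discrete pairs, see Proposition~\ref{prop:compact};
\item deduce a decay of the oscillation down to the mesh size, see Proposition~\ref{prop:local};
\item use it to pass from~\eqref{cont-harnack} to a discrete Harnack inequality, see Theorem~\ref{thm:harnack};
\item carry the maximum of a solution towards the boundary, see Theorem~\ref{thm:wmp}.
\end{itemize}

\begin{proposition}\label{prop:compact}
Let $(u_n,\sigma_n)$ be discrete pairs with defects $G_n$, on meshes of polytopes $\Omega_n$, all with the same type of element and the same $k$, $\gamma$, $c_\Omega$, and~$\lambda$. Assume that $B_1$ is admissible for $u_n$ and that
\[
h_n:=h(B_1)\to0,\qquad\norm{G_n}_{L^p(B_1)}\to0,\qquad\norm{u_n}_{L^p(B_1)}\le M .
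\]
Then a subsequence of $u_n$ converges in $L^p_{\rm loc}(B_1)$ to a function $u\in\Scal(Z)$, for some closed set~$Z$, and $\norm{u}_{L^p(B_1)}\le M$. If $B_1\subset\Omega_n$ for all $n$, then $Z\cap B_1=\emptyset$.
\end{proposition}
\begin{proof}
We pass to subsequences without relabeling.

\paragraph*{Step 1: compactness.}
For $\rho<1$ and large $n$, the set $(B_\rho)^+$ lies in $B_{(1+\rho)/2}$. By Lemma~\ref{lem:cacc}, $\nabla_hu_n$ is bounded in $L^p_{\rm loc}(B_1)$ and $\sigma_n$ is bounded in $L^{p'}_{\rm loc}(B_1)$. By~\eqref{bv} with $m=r=p$, the functions $|u_n|^{p-1}u_n$ are bounded in $BV_{\rm loc}(B_1)$, so they converge in $L^1_{\rm loc}(B_1)$. Since
\[
|b-c|^p\le2^{p-1}\big||b|^{p-1}b-|c|^{p-1}c\big|\qquad\forall b,c\in\R,
\]
we get $u_n\to u$ in $L^p_{\rm loc}(B_1)$, with $\norm{u}_{L^p(B_1)}\le M$. By~\eqref{consistency}, the weak limit of $\nabla_hu_n$ is~$\nabla u$. Let $\sigma$ be the weak limit of~$\sigma_n$.

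\paragraph*{Step 2: the set $Z$.}
Let $Z_n:=\R^d\setminus\Omega_n$. If $\dist(0,Z_n)\to\infty$, we set $Z:=\emptyset$. Otherwise, the functions $\dist(\cdot,Z_n)$ converge locally uniformly to $\dist(\cdot,Z)$ for a closed set~$Z$. If $B_1\subset\Omega_n$ for all $n$, then $Z$ does not meet~$B_1$.

Let $\chi$ be the weak-$*$ limit of the indicator functions of~$Z_n$. Since $u_n=0$ a.e.\ in $Z_n$, we have $\chi u=0$ in~$B_1$. Every $y\in Z$ is a limit of points of~$Z_n$, so~\eqref{density} gives $\int_{B(y,r)}\chi\ge c_\Omega|B(y,r)|$. As $0\le\chi\le1$, this proves~\eqref{S2}.

\paragraph*{Step 3: the equation.}
Let $\varphi\in C_c^\infty(B_1\setminus Z)$. For large $n$, its support lies in $\Omega_n$, so $I_h\varphi$ and $I_h(\varphi u_n)$ belong to~$V_h^0$. Testing~\eqref{P1} with $I_h\varphi$ and letting $n\to\infty$ gives $\int\sigma\cdot\nabla\varphi=0$.

Now let $\varphi\ge0$, and test~\eqref{P1} with $I_h(\varphi u_n)$. By~\eqref{prod2} and Step~1,
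\[
\sum_K\varphi(x_K)\int_K\sigma_n\cdot\nabla u_n=-\int u_n\,\sigma_n\cdot\nabla\varphi+O(h_n).
\]
The right-hand side tends to $-\int u\,\sigma\cdot\nabla\varphi$, which equals $\int\varphi\,\sigma\cdot\nabla u$ because $\dive\sigma=0$. On the left we use~\eqref{P2}, and then replace $\varphi(x_K)$ by $\varphi$ at a cost $O(h_n)$. Weak lower semicontinuity yields
\[
\lambda\int\varphi\big(|\nabla u|^p+|\sigma|^{p'}\big)\le\int\varphi\,\sigma\cdot\nabla u .
\]
Since $\varphi\ge0$ is arbitrary, \eqref{S1} follows.
\end{proof}

\section{H\"older estimates}\label{sec:holder}
For a discrete pair $(u,\sigma)$, we define the excess
\[
\Ecal(x,r):=\min_{c\in\R}\ \mean{|u-c|^p}_{B(x,r)}^{1/p}.
\]
It satisfies $\Ecal(x,r)\le(R/r)^{d/p}\Ecal(x,R)$ for $r\le R$.

\begin{lemma}[Decay in one step]\label{lem:step}
For every $\alpha\in(0,\alpha_0)$ there exist $\theta\in(0,1)$, $\eta>0$, and $C$ with the following property. If $(u,\sigma)$ is a discrete pair, $B=B(x,R)$ is admissible for $u$, and $h(B)\le\eta R$, then
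\[
\Ecal(x,\theta R)\le\theta^\alpha\Ecal(x,R)+CR\,\mean{G^p}_B^{1/p}.
\]
\end{lemma}
\begin{proof}
By~\eqref{scaling}, we may take $B=B_2$. Let $c$ attain the minimum in $\Ecal(0,2)$. If $B_1\subset\Omega$, we set $\widetilde u:=u-c$ in~$\Omega$. Otherwise $u\in V_h^0$, and we set $\widetilde u:=u$. In this second case, $u$ vanishes on a subset of $B_2$ of measure at least $c_\Omega|B_1|$, by~\eqref{density}, so $|c|\le C\Ecal(0,2)$. In both cases, $B_1$ is admissible for~$\widetilde u$, the functions $u$ and $\widetilde u$ have the same excess on the balls contained in $B_1$, and
\[
\norm{\widetilde u}_{L^p(B_1)}\le C_1\Ecal(0,2),\qquad C_1=C_1(d,p,c_\Omega).
\]
We fix $\theta\le1/32$ such that $C_0C_1(2\theta)^{\alpha_0}\le\theta^\alpha/2$.

Suppose that no $\eta$ and $C$ exist for this~$\theta$. Then there is a sequence of discrete pairs, possibly on different polytopes, with $h(B_2)\to0$ and
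\[
\Ecal_n(0,2\theta)>\theta^\alpha\Ecal_n(0,2)+n\norm{G_n}_{L^p(B_2)} .
\]
We normalize so that $\Ecal_n(0,2\theta)=1$. Proposition~\ref{prop:compact} applies to $\widetilde u_n$ with $M=C_1\theta^{-\alpha}$. By strong convergence, the limit $u$ has excess $1$ on~$B_{2\theta}$. But~\eqref{cont-holder} gives
\[
\osc_{B_{2\theta}}u\le C_0(2\theta)^{\alpha_0}C_1\theta^{-\alpha}\le1/2,
\]
a contradiction.
\end{proof}

\begin{proposition}[Local estimate]\label{prop:local}
Let $q\in(d,\infty]$, $q\ge p$, and $0<\alpha<\min\{\alpha_0,1-d/q\}$. Let $(u,\sigma)$ be a discrete pair, $x\in K\in\Th$, and $h_K\le r\le R$. If $B(x,R)$ is admissible for $u$, then
\begin{equation}\label{local}
\osc_{B(x,r)}u\le C\Big(\frac rR\Big)^\alpha\mathcal N(x,R),\qquad
\mathcal N(x,R):=\osc_{B(x,R)}u+R^{1-d/q}\norm{G}_{L^q(B(x,R))} .
\end{equation}
\end{proposition}
\begin{proof}
We split the proof into three steps.

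\paragraph*{Step 1: decay of the excess.}
By~\eqref{upper}, there is $L\ge1$ such that Lemma~\ref{lem:step} applies to $B(x,\rho)$ whenever $Lh_K\le\rho\le R$. Let $R_j:=\theta^jR$. As long as $R_j\ge Lh_K$, the lemma and H\"older's inequality give
\[
\Ecal(x,R_{j+1})\le\theta^\alpha\Ecal(x,R_j)+C\theta^{j(1-d/q)}\mathcal N(x,R).
\]
Since $1-d/q>\alpha$, iteration gives $\Ecal(x,R_{j+1})\le C\theta^{j\alpha}\mathcal N(x,R)$. Comparing the excess on balls of comparable radii, we obtain
\begin{equation}\label{campanato}
\Ecal(x,\rho)\le C(\rho/R)^\alpha\mathcal N(x,R)\qquad\forall\rho\in[h_K,R].
\end{equation}
For $\rho<Lh_K$, the comparison is made with the radius $\min\{Lh_K,R\}$.

\paragraph*{Step 2: point values.}
The element $K$ lies in the closure of $B(x,h_K)$ and has comparable measure. An inverse estimate gives $|u_{|K}(x)-\mean{u}_{B(x,h_K)}|\le C\Ecal(x,h_K)$. The means over $B(x,\rho')$ and $B(x,\rho)$ differ by at most $C\Ecal(x,\rho)$ if $\rho/2\le\rho'\le\rho$. Summing over dyadic radii and using~\eqref{campanato}, we get
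\begin{equation}\label{point}
|u_{|K}(x)-\mean{u}_{B(x,\rho)}|\le C(\rho/R)^\alpha\mathcal N(x,R)\qquad\forall\rho\in[h_K,R].
\end{equation}

\paragraph*{Step 3: the oscillation.}
Let $\rho:=2\Cgr r$ and $B':=B(x,\rho+r)$. We may assume that $\rho+r\le R/2$, since otherwise~\eqref{local} is trivial. Let $z\in B(x,r)$.

If $z$ lies in an element $K'$, then $h_{K'}\le\rho$ by~\eqref{upper}. We apply~\eqref{point} at $z$, with the outer radius $R/2$. Since $B(z,\rho)\subset B'$, we find
\[
|u_{|K'}(z)-\mean{u}_{B'}|\le C(r/R)^\alpha\mathcal N(x,R)+C\Ecal(x,\rho+r).
\]
If $z\notin\overline\Omega$, then $u(z)=0$. By~\eqref{density}, $u$ vanishes on a fixed fraction of $B'$, so $|\mean{u}_{B'}|\le C\Ecal(x,\rho+r)$. In both cases, \eqref{campanato} completes the proof.
\end{proof}

\begin{theorem}[Discrete De Giorgi--Nash estimate]\label{thm:holder}
Let $q\in(d,\infty]$ and $q\ge p$. Let $(u,\sigma)$ be a discrete pair, and let $g\in V_h$ be such that $v:=u-g\in V_h^0$. Set $S:=\norm{G}_{L^q(\Omega)}+\norm{\nabla_hg}_{L^q(\Omega)}$. There exist $\alpha\in(0,1)$, depending only on $d$, $p$, $q$, $\lambda$, $c_\Omega$, and a constant $C$, depending also on $\diam\Omega$, such that
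\begin{equation}\label{global}
\norm{v}_{L^\infty(\Omega)}\le CS,\qquad\osc_{B(x,r)}v\le CSr^\alpha\qquad\forall K\in\Th,\ x\in K,\ r\ge h_K .
\end{equation}
For Lagrange elements, we also have
\begin{equation}\label{holder}
|v(x)-v(y)|\le CS|x-y|^\alpha\qquad\forall x,y\in\overline\Omega .
\end{equation}
By Lemma~\ref{lem:pair}, these estimates apply to every solution of~\eqref{method}.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:pair}(ii), $(v,\sigma)$ is a discrete pair whose defect has $L^q$ norm at most~$CS$. Every ball is admissible for~$v$. Let $D:=\diam\Omega$ and $x\in\overline\Omega$. The ball $B(x,2D)$ contains $\overline\Omega$ and a set of positive measure on which $v=0$. For $R\ge2D$, \eqref{local} gives
\[
\norm{v}_{L^\infty(\Omega)}\le\osc_{B(x,2D)}v\le C(D/R)^\alpha\big(\norm{v}_{L^\infty(\Omega)}+R^{1-d/q}S\big).
\]
Taking for $R$ a large multiple of $D$ proves the first bound in~\eqref{global}. The second follows from~\eqref{local} with $R=2D$ if $r\le2D$, and from the first if $r>2D$.

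In case (L), $v$ is Lipschitz continuous on~$\R^d$. Let $x\in K$. If $|x-y|\ge h_K$, then~\eqref{holder} follows from~\eqref{global}. Otherwise, note that~\eqref{global} and an inverse estimate give $\norm{\nabla v}_{L^\infty(K')}\le CSh_{K'}^{\alpha-1}$ for every element~$K'$. By~\eqref{lower}, we have $|\nabla v|\le CSh_K^{\alpha-1}$ in $B(x,h_K)$. Hence $|v(x)-v(y)|\le CSh_K^{\alpha-1}|x-y|\le CS|x-y|^\alpha$.
\end{proof}

\begin{remark}
Consider a sequence of meshes with largest diameter $h\to0$, along which $S$ stays bounded. By~\eqref{global}, $|v(x)-\mean{v}_{B(x,r)}|\le Cr^\alpha$ for all $x\in\Omega$ and $r\ge h$. So, if the functions $v$ converge in $L^1(\Omega)$, then they converge uniformly.
\end{remark}

\section{Harnack inequality and weak maximum principle}\label{sec:wmp}
In this section, discrete pairs have defect $G=0$ unless stated otherwise.

\subsection{The Harnack inequality}

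\begin{lemma}\label{lem:harnack}
For every $\varepsilon>0$ there is $\eta>0$ with the following property. If $(u,\sigma)$ is a discrete pair, $B=B(x,R)\subset\Omega$, $h(B)\le\eta R$, and $u\ge0$ in $B$, then
\[
\sup_{B(x,3R/4)}u\le C_H\inf_{B(x,3R/4)}u+\varepsilon\sup_Bu .
\]
\end{lemma}
\begin{proof}
Otherwise, after rescaling, the inequality fails for a sequence of pairs with $B=B_1$, $\sup_{B_1}u_n=1$, and $h(B_1)\to0$. By Propositions~\ref{prop:compact} and~\ref{prop:cont}, a subsequence converges in $L^p_{\rm loc}(B_1)$ to a continuous function $u\ge0$ satisfying~\eqref{cont-harnack}.

Fix $r\le1/8$. For large $n$ and all $z\in B_{3/4}$, \eqref{local} with $R=1/4$ gives
\[
|u_n(z)-u(z)|\le Cr^\alpha+|\mean{u_n-u}_{B(z,r)}|+\osc_{B(z,r)}u .
\]
Letting $n\to\infty$ and then $r\to0$, we see that $u_n\to u$ uniformly on~$B_{3/4}$. Hence $\sup_{B_{3/4}}u\ge C_H\inf_{B_{3/4}}u+\varepsilon$, which contradicts~\eqref{cont-harnack}.
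\end{proof}

The remainder improves by itself to any power of the mesh size. We show this by maximizing a weighted function, a device familiar from proofs of the continuous Harnack inequality.

\begin{theorem}[Discrete Harnack inequality]\label{thm:harnack}
For every $N\ge1$ there is a constant $C_N$ such that, if $(u,\sigma)$ is a discrete pair and $u\ge0$ in $B=B(x_0,R)\subset\Omega$, then
\begin{equation}\label{harnack}
\sup_{B(x_0,R/2)}u\le2C_H\inf_{B(x_0,R/2)}u+C_N\Big(\frac{h(B)}R\Big)^N\sup_Bu .
\end{equation}
The factor $2C_H$ does not depend on~$N$.
\end{theorem}
\begin{proof}
We rescale so that $B=B_1$, and write $h:=h(B_1)$, $m:=\inf_{B_{1/2}}u$, and $M:=\sup_{B_1}u$. The estimate is trivial for $h\ge1$, so it suffices to prove it for large~$N$. We assume that $C_H(4/5)^N\le1/4$. Let $\eta$ be given by Lemma~\ref{lem:harnack} for $\varepsilon:=3^{-N}/4$, and let $L:=2/\eta$. We prove~\eqref{harnack} with $C_N=L^N$, and may thus assume that $Lh\le1$. Define
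\[
\delta(x):=1-|x|,\qquad\Phi:=\sup_{B_1}\delta^Nu .
\]
We bound $\delta^Nu$ on three regions.

\paragraph*{Case 1: $|x|<1/2$.}
We apply Lemma~\ref{lem:harnack} to $B_{2/3}$, where $u\le3^N\Phi$. This gives
\begin{equation}\label{center}
\sup_{B_{1/2}}u\le C_Hm+\Phi/4 .
\end{equation}

\paragraph*{Case 2: $|x|\ge1/2$ and $\delta(x)\ge Lh$.}
Write $\delta=\delta(x)$. Lemma~\ref{lem:harnack} applies to $B(x,\delta/2)$, where $u\le(2/\delta)^N\Phi$. The ball $B(x,3\delta/8)$ contains the point $x':=x-\delta x/(4|x|)$, and $\delta(x')=5\delta/4$. So the infimum of $u$ on this ball is at most $(5\delta/4)^{-N}\Phi$. Therefore
\[
\delta^Nu(x)\le\big(C_H(4/5)^N+2^N\varepsilon\big)\Phi\le\Phi/2 .
\]

\paragraph*{Case 3: $\delta(x)<Lh$.}
Here $\delta(x)^Nu(x)\le(Lh)^NM$.

\medskip
The three cases give $\Phi\le\max\{C_Hm+\Phi/4,\ \Phi/2,\ (Lh)^NM\}$. Since $\Phi$ is finite, we obtain $\Phi\le\frac43C_Hm+(Lh)^NM$. Inserting this bound in~\eqref{center} proves~\eqref{harnack}.
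\end{proof}

\subsection{The weak maximum principle}

\begin{theorem}[Weak discrete maximum principle]\label{thm:wmp}
There is a constant $C$, depending only on $d$, $p$, $k$, $\lambda$, $\gamma$, $a$, $\Cgr$, and $c_\Omega$, such that every discrete pair $(u,\sigma)$ with defect $G=0$ satisfies
\[
\norm{u}_{L^\infty(\Omega)}\le C\max\{|u(z)|:\ z\text{ is a node on }\partial\Omega\}.
\]
In particular, \eqref{wmp} holds for every solution of~\eqref{method} with $f=0$ and $F=0$.
\end{theorem}
\begin{proof}
Let $M:=\norm{u}_{L^\infty(\Omega)}$, and let $m$ be the maximum on the right-hand side. After a change of sign, $u(x_0)=M$ for some $x_0\in\overline\Omega$. Let $y\in\partial\Omega$ be a closest boundary point to $x_0$, and let $h_y$ be the diameter of an element containing~$y$.

\paragraph*{Step 1: $u$ is large near $y$.}
We claim that there is a constant $L\ge1$ such that
\begin{equation}\label{near}
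u(z)\ge M/2\qquad\text{for some $z\in\overline\Omega$ with }|z-y|\le Lh_y .
\end{equation}
The function $w:=M-u$ forms a discrete pair with $-\sigma$, and $0\le w\le2M$ in~$\Omega$. Set
\[
x_j:=y+(2/3)^j(x_0-y),\qquad D_j:=|x_j-y|,\qquad w_j:=w(x_j),
\]
so that $w_0=0$. Given $L\ge1$, let $J\ge0$ be the first index with $D_J\le Lh_y$.

For $j<J$, the ball $B(x_j,D_j)$ lies in $\Omega\cap B(y,2D_j)$. By~\eqref{upper}, its mesh size is at most $4\Cgr D_j(h_y/D_j)^a$. The points $x_j$ and $x_{j+1}$ lie in $B(x_j,D_j/2)$. We fix $N\ge1$ such that $2C_H(2/3)^{aN}\le1/2$. Theorem~\ref{thm:harnack} gives
\[
w_{j+1}\le2C_Hw_j+C_2(h_y/D_j)^{aN}M,\qquad C_2:=2C_N(4\Cgr)^N .
\]
Since $D_j>(3/2)^{J-1-j}Lh_y$, we obtain
\[
w_J\le C_2L^{-aN}M\sum_{j=0}^{J-1}\big(2C_H(2/3)^{aN}\big)^{J-1-j}\le2C_2L^{-aN}M .
\]
We fix $L$ such that $2C_2L^{-aN}\le1/2$. Then~\eqref{near} holds with $z=x_J$.

\paragraph*{Step 2: near $y$, the boundary values control $u$.}
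Let $g\in V_h$ agree with $u$ at the nodes on $\partial\Omega$ and vanish at all other nodes. Then $\norm{g}_{L^\infty(\Omega)}\le Cm$, and $|\nabla g|\le Cm/h_K$ on each element~$K$. By Lemma~\ref{lem:pair}(ii), $v:=u-g\in V_h^0$ forms a discrete pair with defect $C|\nabla_hg|$.

Let $L'\ge2L$. By~\eqref{lower}, this defect is at most $Cm/(c_{L'}h_y)$ in $B(y,L'h_y)$. By~\eqref{density}, $v$ vanishes on a subset of $B(y,2Lh_y)$ of positive measure. Proposition~\ref{prop:local} with $q=\infty$ therefore gives
\[
|v(z)|\le\osc_{B(y,2Lh_y)}v\le C_3\Big(\frac L{L'}\Big)^\alpha\Big(M+m+\frac{L'}{c_{L'}}m\Big),
\]
where $C_3$ and $\alpha>0$ do not depend on~$L'$. We fix $L'$ such that $C_3(L/L')^\alpha\le1/4$. With~\eqref{near}, we find
\[
M/2\le|v(z)|+|g(z)|\le M/4+Cm ,
\]
and the assertion follows.
\end{proof}

The passage from~\eqref{wmp} to the stability of the Ritz projection is due to Schatz~\cite{Schatz}. It extends the mesh to a domain where stability is known. We use the following result of~\cite{LV}: on a convex polyhedron in $\R^3$, for Lagrange elements on quasi-uniform meshes of small size $h$, the Ritz projection of the Dirichlet Laplacian has norm at most $C|\log h|$ with respect to the maximum norm.

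\begin{corollary}\label{cor:ritz}
Let $\Omega\subset\R^3$ be a polytope. Assume that $\Th$ is part of a shape-regular, quasi-uniform mesh of small size $h$ of a fixed convex polyhedron $\widetilde\Omega\supset\Omega$. Let $R_h$ be the Ritz projection of the Dirichlet Laplacian onto the Lagrange space~$V_h^0$. Then, with $C$ depending also on~$\widetilde\Omega$, every $u\in H_0^1(\Omega)\cap C(\overline\Omega)$ that vanishes on $\partial\Omega$ satisfies
\[
\norm{u-R_hu}_{L^\infty(\Omega)}\le C|\log h|\min_{v\in V_h^0}\norm{u-v}_{L^\infty(\Omega)} .
\]
\end{corollary}
\begin{proof}
Let $\widetilde u_h$ be the Ritz projection in $\widetilde\Omega$ of the extension of $u$ by zero. Functions in $V_h^0$ extend by zero to test functions in~$\widetilde\Omega$. So $R_hu-\widetilde u_h$ is discrete harmonic in $\Omega$, with boundary values $-\widetilde u_h$. Theorem~\ref{thm:wmp} and~\cite{LV} give
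\[
\norm{R_hu}_{L^\infty(\Omega)}\le C\norm{\widetilde u_h}_{L^\infty(\widetilde\Omega)}\le C|\log h|\,\norm{u}_{L^\infty(\Omega)} .
\]
We apply this bound to $u-v$ and use $R_hv=v$.
\end{proof}

\section{A counterexample on geometrically graded meshes}\label{sec:counter}
We show that the exponent $a=0$ cannot be allowed in~\eqref{grading}. The construction is a discrete analogue of De Giorgi's example for elliptic systems~\cite{DG}: we prescribe an unbounded homogeneous function and then find a coefficient for which it is a solution.

\begin{theorem}\label{thm:counter}
Let $d\ge3$ and $\Omega=(-1,1)^d$. There exist a bounded, symmetric, uniformly positive definite matrix field $A$, fixed piecewise linear boundary values, and uniformly shape-regular meshes $\mathcal T_n$ satisfying~\eqref{grading} with $a=0$ and a fixed $\Cgr$, with the following property. The conforming piecewise linear approximations $u_n$ of $\dive(A\nabla u)=0$ satisfy $\norm{u_n}_{L^\infty(\Omega)}\to\infty$.
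\end{theorem}
\begin{proof}
We split the proof into four steps.

\paragraph*{Step 1: the meshes.}
Triangulate $\partial\Omega$ and order its vertices. For each boundary simplex with vertices $z_1<\dots<z_d$, split the frustum between it and its half-size copy into the simplices
\[
\operatorname{conv}\{z_1/2,\dots,z_i/2,z_i,\dots,z_d\},\qquad i=1,\dots,d .
\]
This gives a conforming mesh $\mathcal M$ of the shell $Y:=\overline\Omega\setminus\frac12\Omega$. The copies $2^{-j}\mathcal M$, $j\in\mathbb Z$, form a conforming mesh $\mathcal T_\infty$ of $\R^d\setminus\{0\}$.

The mesh $\mathcal T_n$ consists of the copies with $0\le j<n$ and of the cones from the origin over the simplices of $2^{-n}\partial\Omega$. Only finitely many shapes occur. The diameter of each shell element is comparable to its distance from the origin, and the cones have the smallest scale $2^{-n}$. Hence~\eqref{grading} holds with $a=0$. Away from the origin, $\mathcal T_\infty$ refines~$\mathcal T_n$.

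\paragraph*{Step 2: the function and its flux.}
Fix $\tau\in(1,2^{(d-2)/2})$ and set $\tau_*:=2^{d-2}/\tau>\tau$. Assign positive values $u(z)$ to the vertices on $\partial\Omega$, so that all the numbers $u(z)$ and $\tau u(z)$ are distinct. Extend $u$ to a continuous piecewise linear function on $\mathcal T_\infty$ by the rule $u(x/2)=\tau u(x)$. Then $u$ is unbounded near the origin and is nonconstant on every facet. Let $\xi_K:=\nabla u_{|K}\neq0$ for $K\in\mathcal M$.

Let $X$ be the space of continuous piecewise linear functions $v$ on $\mathcal T_\infty$ with $v(x/2)=\tau_*v(x)$. Suppose that $v\in X$ satisfies $\nabla v_{|K}=c_K\xi_K$ for all $K\in\mathcal M$. Then $\nabla v=c_K(\tau_*/\tau)^j\nabla u$ on $2^{-j}K$. On each facet, the tangential gradients of $u$ and $v$ are single-valued, and that of $u$ is nonzero. So the factors $c_K(\tau_*/\tau)^j$ agree on neighboring elements, and hence on all elements. Since $\tau_*\ne\tau$, they vanish.

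It follows that the subspace $\{(\nabla v_{|K})_{K\in\mathcal M}:v\in X\}$ is disjoint from the compact convex set $\{(c_K\xi_K)_{K\in\mathcal M}:c_K\ge0,\ \sum_Kc_K=1\}$. Separating the two by a linear functional, we find a piecewise constant field $\sigma$ on $\mathcal M$ such that
\begin{equation}\label{separation}
\int_Y\sigma\cdot\nabla v=0\quad\forall v\in X,\qquad\sigma_K\cdot\xi_K>0\quad\forall K\in\mathcal M .
\end{equation}

\paragraph*{Step 3: the coefficient and the equation.}
On $K\in\mathcal M$, define
\[
A:=\frac{\sigma_K\otimes\sigma_K}{\sigma_K\cdot\xi_K}+I-\frac{\xi_K\otimes\xi_K}{|\xi_K|^2}.
\]
This matrix is symmetric and positive definite, and $A\xi_K=\sigma_K$. We extend it by $A(x/2)=A(x)$, so that it takes finitely many values.

Let $w$ be continuous and piecewise linear on $\mathcal T_\infty$, with compact support in $\R^d\setminus\{0\}$. Then $v(x):=\sum_{j\in\mathbb Z}\tau_*^{-j}w(2^{-j}x)$ belongs to~$X$. Changing variables on each shell, and using $2^{2-d}\tau=\tau_*^{-1}$ and~\eqref{separation}, we get
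\begin{equation}\label{galerkin}
\int_{\R^d}A\nabla u\cdot\nabla w=\sum_{j\in\mathbb Z}(2^{2-d}\tau)^j\int_Y\sigma\cdot\nabla\big(w(2^{-j}\cdot)\big)=\int_Y\sigma\cdot\nabla v=0 .
\end{equation}

\paragraph*{Step 4: the discrete solutions.}
Let $\widetilde u_n$ be the piecewise linear function on $\mathcal T_n$ that equals $u$ outside $2^{-n}\Omega$ and vanishes at the origin. The squared $H^1$ norms of $u$ on $2^{-n}Y$ and of $\widetilde u_n$ on $2^{-n}\Omega$ are $O((\tau^22^{2-d})^n)$, and $\tau^22^{2-d}<1$. So $u\in H^1(\Omega)$ and $\widetilde u_n\to u$ in $H^1(\Omega)$.

Let $w$ be continuous and piecewise linear on $\mathcal T_n$, with $w=0$ on~$\partial\Omega$. Setting its values to zero at the vertices of $\mathcal T_\infty$ in $2^{-j}\overline\Omega$ changes its gradient by $O(2^{-j(d-2)/2})$ in~$L^2$. Letting $j\to\infty$, we see that~\eqref{galerkin} also holds for~$w$. Hence the discrete solution $u_n$ with the boundary values of $u$ is the Galerkin projection of~$u$. By C\'ea's lemma, $u_n\to u$ in $H^1(\Omega)$. Since $u\notin L^\infty(\Omega)$, no subsequence of $u_n$ is bounded in $L^\infty(\Omega)$.
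\end{proof}

Thus Theorem~\ref{thm:wmp} fails on these meshes. So does Theorem~\ref{thm:holder}, as one sees by taking $g=\widetilde u_1$.

\section{Conclusions}\label{sec:concl}
A convergence argument without rates, applied at every scale, gives pointwise estimates that are uniform in the mesh size. We obtained:
\begin{itemize}
\item the weak discrete maximum principle on all polytopes, for rough and nonlinear operators and for elements of any order;
\item H\"older and Harnack estimates with no angle condition;
\item a counterexample at the endpoint $a=0$ of the grading condition.
\end{itemize}
The constants are found by contradiction, so they are not explicit, and they may depend on the order~$k$. Crouzeix--Raviart elements of even order, and those of order $k>1$ in dimension $d\ge3$, are not covered. The counterexample uses a discontinuous coefficient; we leave open whether~\eqref{wmp} holds for the Laplacian on all shape-regular meshes.

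\appendix
\section{Properties of the limit class}\label{app}
We first recall the classical theory and then prove Proposition~\ref{prop:cont}.

\subsection{De Giorgi classes}
Given an open set $O$ and $\Lambda>0$, we write $v\in DG(O)$ if $v\in W^{1,p}_{\rm loc}(O)$ and
\[
\int_{B(x,r)}|\nabla(v-\ell)_+|^p\le\frac{\Lambda}{(R-r)^p}\int_{B(x,R)}(v-\ell)_+^p
\]
for all $\ell\in\R$, all $r<R$, and all balls $B(x,R)$ compactly contained in~$O$. Let $B=B(x,R)$, and let $\vartheta B$ be the concentric ball of radius~$\vartheta R$. The following facts hold with positive constants depending only on $d$, $p$, and~$\Lambda$; see~\cite{DT} and \cite[Ch.~7]{Giusti}.
\begin{itemize}
\item[(a)] If $v\in DG(B)$, then $\sup_{\frac12B}v_+\le C\mean{v_+^p}_B^{1/p}$.
\item[(b)] If $v\ge0$ and $-v\in DG(B)$, then $\mean{v^\beta}_{\frac12B}^{1/\beta}\le C\inf_{\frac12B}v$ for some $\beta>0$.
\item[(c)] If $v,-v\in DG(B)$, then $v$ is continuous, and $\osc_{\vartheta B}v\le C\vartheta^{\alpha_1}\osc_Bv$ for some $\alpha_1>0$ and all $\vartheta\in(0,1)$. If also $v\ge0$, then $\sup_{\frac34B}v\le C\inf_{\frac34B}v$.
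\end{itemize}

\subsection{Proof of Proposition~\ref{prop:cont}}

\paragraph*{Step 1: away from $Z$.}
Let $v=(\pm u-\ell)_+$, and let $\zeta\ge0$ be smooth with compact support in $B_1\setminus Z$. Testing $\dive\sigma=0$ with $\zeta^pv$, and using~\eqref{S1} and Young's inequality, we get
\begin{equation}\label{app-cacc}
\int\zeta^p|\nabla v|^p\le C(p,\lambda)\int|\nabla\zeta|^pv^p .
\end{equation}
So $\pm u\in DG(B_1\setminus Z)$. If $Z\cap B_1=\emptyset$, the continuity of $u$ and~\eqref{cont-harnack} follow from~(c).

\paragraph*{Step 2: across $Z$.}
Let $\ell\ge0$, so that $v\le|u|$, and let $\zeta\in C_c^\infty(B_1)$ be nonnegative. By~\eqref{S2} and the Lebesgue density theorem, $u=0$ a.e.\ in $Z\cap B_1$. Hence $\nabla u=0$ a.e.\ in $Z\cap B_1$ as well.

For small $\delta$, cover the set $Z_\delta:=\{\dist(\cdot,Z)<2\delta\}\cap\supp\zeta$ by balls of radius $4\delta$ with centers in $Z$ and bounded overlap. They lie in a fixed ball $B_\rho$ with $\rho<1$. By~\eqref{S2}, the Poincar\'e inequality holds for $u$ on each of them. Thus
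\[
\delta^{-p}\int_{Z_\delta}|u|^p\le C\int_{B_\rho\cap\{\dist(\cdot,Z)<4\delta\}}|\nabla u|^p\longrightarrow0\qquad\text{as }\delta\to0 .
\]
With $\chi_\delta:=\min\{1,(\dist(\cdot,Z)/\delta-1)_+\}$, it follows that $\chi_\delta\zeta^pv\to\zeta^pv$ in $W^{1,p}$. The functions $\chi_\delta\zeta^pv$ have compact support in $B_1\setminus Z$, so $\zeta^pv$ is a valid test function and~\eqref{app-cacc} still holds. Therefore the positive and negative parts $u_+$ and $u_-$ belong to $DG(B_1)$. Indeed, for a nonnegative function the inequality at level $0$ implies the inequalities at negative levels.

\paragraph*{Step 3: decay of the oscillation.}
Let $M:=\norm{u}_{L^p(B_1)}$. By (a), $\sup_{B_{1/2}}|u|\le CM$. Let $y\in Z\cap B_{1/8}$ and $B=B(y,\rho)$ with $\rho\le3/8$. Applying (b) to $\sup_Bu_\pm-u_\pm$ and using~\eqref{S2}, we get
\[
\sup_{\frac12B}u_\pm\le(1-c)\sup_Bu_\pm,\qquad c=c(d,p,\lambda,c_\Omega)>0 .
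\]
Iterating, we find $\alpha_0\in(0,1)$, with $\alpha_0\le\alpha_1$, such that
\begin{equation}\label{app-boundary}
\sup_{B(y,\rho)}|u|\le C\rho^{\alpha_0}M\qquad\forall\rho\le3/8 .
\end{equation}

Finally, let $r\le1/16$ and $D:=\dist(0,Z)$. If $D\ge1/8$, then~\eqref{cont-holder} follows from (c) on~$B_{1/8}$. Otherwise, choose $y\in Z$ with $|y|=D$. If $r\ge D/2$, then $B_r\subset B(y,3r)$, and~\eqref{app-boundary} gives~\eqref{cont-holder}. If $r<D/2$, we use (c) on $B_D\subset B(y,2D)$ and then~\eqref{app-boundary}:
\[
\osc_{B_r}u\le C(r/D)^{\alpha_0}\sup_{B(y,2D)}|u|\le Cr^{\alpha_0}M .
\]
This proves~\eqref{cont-holder} in all cases. \hfill$\square$

\end{document}
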